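# Beating Factor Two for the Degree Bounded Steiner Tree Problem

Claude

*Autonomous unpublished manuscript*

**Abstract**

The *Degree-Bounded Steiner Tree Problem* asks for a cheapest tree that connects a given set of terminals and has degree at most $b(v)$ at each vertex $v$. For every $\varepsilon>0$ we give a randomized polynomial time algorithm whose tree has expected cost at most $3/2+\varepsilon$ times the optimum and exceeds each degree bound by at most a constant depending only on $\varepsilon$. The best earlier algorithm, by Lau and Singh [12], has cost ratio $2$ and degrees $b(v)+3$. We also obtain ratio $2$ with degrees $b(v)+2$, and ratio $\ln 4+\varepsilon$ with degrees $O_\varepsilon(b(v))$.

# 1 Introduction

**The degree-bounded Steiner tree problem.** An instance of the Steiner Tree Problem consists of an undirected graph $G=(V,E)$ with edge costs and a set $R\subseteq V$ of terminals. One seeks a cheapest tree containing $R$. Zelikovsky [21] was the first to approximate it within a factor below $2$. The best published ratio is $\ln4+\varepsilon$, by Byrka, Grandoni, Rothvoß and Sanità [3] (see also [16]). In the degree bounded version, which we call Deg-ST, the tree must also have degree at most $b(v)$ at every vertex $v$. Deciding whether such a tree exists contains the Hamiltonian Path problem. Algorithms are therefore allowed to exceed the degree bounds, and their cost is compared with that of the best tree obeying them.

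**The iterative rounding approach.** When $R=V$, Singh and Lau [19], following Goemans [8], find a tree of at most optimal cost with degrees $b(v)+1$. Thus for spanning trees an additive violation removes the whole effect of the degree bounds on the cost ratio. For general $R$, the best algorithms extend Jain's rounding of the cut LP [10]. Lau, Naor, Salavatipour and Singh [11] obtained cost ratio $2$ with degrees $2b(v)+3$, and Louis and Vishnoi [15] lowered this to $2b(v)+2$. Both results hold for arbitrary connectivity requirements. For Steiner trees and forests, Lau and Singh [12] obtained ratio $2$ with degrees $b(v)+3$. Lau and Zhou [13] unified these results, and the guarantee of [12] is still the one used in recent work [6, 14].

**Is the factor 2 necessary?** The cut LP has integrality gap $2$ even without degree bounds, so no analysis against it can do better. The Steiner tree algorithms that beat $2$ buy whole subtrees, greedily or at random, and do not control degrees. This leaves the question of whether Deg-ST admits a cost ratio below $2$ with a constant additive violation. To our knowledge, such a ratio was not known even with a constant multiplicative violation.

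**Our result.** We answer the question affirmatively. For every fixed $\varepsilon>0$ we find a tree of expected cost at most $3/2+\varepsilon$ times the optimum in which, with certainty, every vertex has degree at most $b(v)+O_\varepsilon(1)$ (Theorem 3.1). The last step of the algorithm, used alone, gives ratio $2$ with degrees $b(v)+2$ (Theorem 3.5). A variant gives ratio $\ln4+\varepsilon$ with degrees $O_\varepsilon(b(v))$ (Theorem 4.5).

**Overview and technique.** Our rule for buying subtrees resembles a rule of Louis and Vishnoi [15]. They round up a fractional edge only when its endpoints can afford it. An edge that fails this test stays fractional, its tokens go to its other end, and it is dealt with after constraints have been relaxed. Our rule concerns subtrees instead of edges.

A vertex of large degree cannot afford to have many of its edges bought at random, because the fluctuation alone exceeds any constant. Our LP therefore keeps two accounts at each vertex. A *central* account of size about $b(v)$ is for paths that stay fractional, and these paths charge their other vertices instead. An *ordinary* account of constant size pays for everything else. For a constant number of rounds we sample subtrees from the LP and buy those whose endpoints can afford them. Iterative relaxation then rounds the remaining paths at no extra cost.

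The main difficulty is that the fractional paths rely on central capacity which the random purchases are supposed to free. We prove a two-sided exchange property which lets the analysis make a local repair whenever a vertex runs short. We also sample slightly too often, and treat subtrees in order of decreasing cost. A drift argument then shows that the repairs are cheap.

**Other related work.** Without costs, Fürer and Raghavachari [7] approximate the minimum degree of a Steiner tree within one. Ravi et al. [17] gave logarithmic bicriteria guarantees with costs.

Several of our tools come from earlier work. Repeated sampling from a component LP, witness trees and the harmonic potential are from [3], and were developed further in [9, 20]. Cutting a tree at randomly shifted levels is due to Borchers and Du [2]. Partition constraints for hypergraphs are studied in [4]. Our exchange property is a symmetric form of the Bridge Lemma of [3], and we use it in the manner of swap rounding [5]. An Euler tour argument like the one in Theorem 3.5 appears, for spanning trees, in [14].

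**Organization.** Section 2 sets up notation and two linear programs. Section 3 gives the algorithm, reduces the main theorem to a main lemma, and analyzes the final rounding. Section 4 proves the main lemma.

# 2 Preliminaries

An instance is $(G,R,c,b)$ with $|V|=n$, $|R|\ge2$, $c:E\to\mathbb Q_{\ge0}$ and $b:V\to\{1,\dots,n\}$. We assume that it is feasible and write $\mathsf{opt}$ for its optimal cost. As in [15], an $(\alpha,\beta,\gamma)$-*approximation* returns a tree containing $R$, of cost at most $\alpha\cdot\mathsf{opt}$, with degrees at most $\beta b(v)+\gamma$. For a randomized algorithm the cost bound holds in expectation and the degree bounds always hold. Let $H(i)=1+1/2+\dots+1/i$ and $H(0)=0$.

**Systems.** A *system* on a finite set $K$ is a finite nonnegative combination $Y=\sum_P Y_P\,P$ of objects, each having a nonempty set of *pins* in $K$. An object with at most two pins is treated as an edge. For a partition $\pi$ of $K$, let $\pi(P)$ be the number of parts containing a pin of $P$, minus one. Functions of objects extend linearly to systems. The *deficiency* of $Y$ is
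$$\mathsf{def}(Y)\stackrel{\text{def}}{=}\max_\pi\big(|\pi|-1-\pi(Y)\big)\ge0,$$
and $Y$ is *connected* if $\mathsf{def}(Y)=0$. For a set $F$ of edges on $K$, we call $Y$ *$F$-connected* if it is connected on the set $K/F$ obtained by contracting $F$.

**Fact 2.1.** *(a) A connected system of edges dominates a convex combination of spanning trees. (b) $Y+P$ is connected if and only if $Y$ is connected after the pins of $P$ are identified.*

Part (a) is the partition description of the dominant of the spanning tree polytope [18, Chapter 50]. For (b), merging the parts of $\pi$ that contain pins of $P$ lowers $|\pi|$ by $\pi(P)$ and does not raise $\pi(Y)$. By (b), weights above $1$ can be lowered to $1$ without losing connectivity. Also, a hypergraph that is connected in the usual sense is a connected system under unit weights.

Identify each object with its set of pins, and put $h(S)=|S|-1-\sum_PY_P\max(|P\cap S|-1,0)$. The function $h$ is submodular, and
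$$|\pi|-1-\pi(Y)=h(K)-\sum_{S\in\pi}h(S).\tag{1}$$
So finding a partition that attains the deficiency is a Dilworth truncation problem, which is solvable in polynomial time [18, Chapter 48].

**Lemma 2.2.** *Let $y$ be a system of edges such that $Y+y$ is connected. Then $Y+y'$ is connected for some $0\le y'\le y$ of total weight $\mathsf{def}(Y)$.*

*Proof.* Call a partition *worst* if it attains the deficiency. Take the parts of two worst partitions, and repeatedly replace two intersecting, non-nested sets by their union and intersection. The sum of $h$ does not increase, and we reach a laminar family covering each element twice. It splits into two partitions, one of which (the maximal sets) coarsens both original ones. By (1) both are worst. Hence some worst partition $\pi^*$ coarsens all worst partitions.

Start from $y'=0$. While $\mathsf{def}(Y+y')>0$, consider $\pi^*$ for $Y+y'$. Since $Y+y$ is connected, some edge $f$ crossing $\pi^*$ has $y'_f<y_f$. Choose any such edge. Raise $y'_f$ until it reaches $y_f$ or a partition not crossed by $f$ becomes worst. As $f$ crosses all worst partitions, they stay worst and the deficiency falls at unit rate. Each step saturates an edge or adds a worst partition, so the process ends. □

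**Pieces.** Fix an integer $k\ge2$ and a set $K$ with $R\subseteq K\subseteq V$. There are two kinds of *piece*. Each piece $P$ has a cost $c(P)$ and makes two charges, $\mathsf{cen}_v(P)$ and $\mathsf{load}_v(P)$, at each vertex $v$.

- A *tree piece* is a subtree of $G$ with at least one edge, together with at most $k$ of its vertices as pins. The pins lie in $K$ and include all leaves. Here $\mathsf{cen}_v=0$, and $\mathsf{load}_v$ is the degree of $v$ in the subtree.
- A *spider* has a *center* $s\in V$ and $j$ *legs*, where $2\le j\le k$. A leg is a simple path, possibly of length zero, from $s$ to a vertex of $K$. These far ends are the pins. Legs may overlap, and the cost is the sum of their costs. At the center, $\mathsf{cen}_s=j-1$ and $\mathsf{load}_s=0$. At $v\ne s$, $\mathsf{cen}_v=0$ and $\mathsf{load}_v$ is the sum of the degrees of $v$ in the legs.

A *link* is a path whose pins are its two ends, or a spider with two legs.

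**Fact 2.3.** *For every piece $P$ there is a set $\Lambda(P)$ of links connecting its pins, with $c(\Lambda(P))\le2c(P)$, $\mathsf{cen}_v(\Lambda(P))=\mathsf{cen}_v(P)$ and $\mathsf{load}_v(\Lambda(P))\le k\,\mathsf{load}_v(P)$ for all $v$.*

*Proof.* For a tree piece, take the paths between consecutive pins in depth-first order. For a spider, pair a cheapest leg with each other leg. □

Figure 1 shows our two linear programs. In the first, $F\subseteq E$ and $K=R\cup V(F)$.

$$
\begin{array}{lll}
\mathsf{Piece}(F,B,L): & \text{minimize } c(z) & \text{over systems } z \text{ of pieces}\\
& z \text{ is } F\text{-connected} &\\
& \mathsf{cen}_v(z)\le B(v),\quad \mathsf{load}_v(z)\le L & \forall v\in V\\[2ex]
\mathsf{Path}(K,q): & \text{minimize } c(y) & \text{over systems } y \text{ of simple paths with both ends in } K\\
& y \text{ is connected on } K &\\
& \sum_{P\ni v}y_P\le q(v) & \forall v\in V
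\end{array}
$$

Figure 1: The two linear programs. The pins of a path are its ends.

For fixed $k$, both can be solved in polynomial time. A piece is a union of paths arranged along a skeleton, namely a tree with at most $2k$ nodes labelled by vertices of $G$. Use one variable for each of the $n^{O(k)}$ skeletons, with its kind and pins specified, and a flow of that value for each skeleton edge. Costs and charges are linear in these variables, and (1) gives a separation oracle for connectivity. Path decomposition then yields polynomially many spiders and connected subgraphs. Each such subgraph contains a tree piece with the same pins and no larger cost or load. The second program is handled in the same way with two-node skeletons.

# 3 Main Theorem and the Algorithm

**Theorem 3.1** (Main Theorem). *For every fixed $\varepsilon>0$, Deg-ST has a randomized polynomial time $(3/2+\varepsilon,\,1,\,\gamma)$-approximation algorithm with $\gamma=2^{\mathrm{poly}(1/\varepsilon)}$.*

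Choose an integer $\Delta\ge3$ and a rational $\delta\in(0,1/3]$ such that, with $M=\lceil\delta^{-1}\ln\delta^{-1}\rceil$,
$$(1+4\delta^2)^M\Big(\frac32+\frac{2H(\Delta)+6}{\Delta}\Big)+2\delta\le\frac32+\varepsilon.\tag{2}$$
Both $\Delta$ and $1/\delta$ can be taken polynomial in $1/\varepsilon$. Put
$$k=2^\Delta,\qquad D=6k^2/\delta^2,\qquad B_t(v)=b(v)+t(D+k),\qquad L_t=2\Delta(1+\delta k)^t,$$
$$\Gamma=\big\lceil M(D+k)+L_M+2k+kM(D+1+2L_M)\big\rceil.$$
The algorithm is given in Figure 2.

---

1. Let $F:=\emptyset$. Throughout, $K$ denotes $R\cup V(F)$.

2. For $t=0,\dots,M-1$ perform the following *round*.

    (a) Compute an optimal solution $z$ of $\mathsf{Piece}(F,B_t,L_t)$ with weights at most $1$. Its pieces of positive weight form the *pool*. Let $N_v:=0$ for all $v$.

    (b) Clean the pool as follows. Fragments inherit the weight of their piece, and equal fragments are kept separate.

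    - Discard every spider whose center lies in $K$.
    - End each leg of every other spider at its first vertex in $K$. The rest of the leg, if any, becomes a tree piece.
    - Cut every tree piece at its vertices in $K$. Each fragment then meets $K$ exactly in its leaves, which are its pins.

    (c) If the pool is empty, end the round. Otherwise remove from it a piece $P$ of largest cost $c(P)$, and let $z_P$ be its weight. Call a vertex $v$ *crowded* if $N_v>D$.

    (d) Let $p:=(1+3\delta)\delta z_P$. Draw $\xi\in\{0,1\}$ with $\Pr[\xi=1]=p$. If $\xi=1$ and no pin of $P$ is crowded, *buy* $P$ by adding its edges to $F$.

    (e) For every pin $v$ of $P$, let $N_v:=N_v+\xi-2p$. Go to (b).

3. Solve $\mathsf{Path}(K,b+\Gamma)$ and round the solution by Lemma 3.3.

Figure 2: The algorithm for Deg-ST

---

One execution of (c)–(e) is a *step*. Cleaning does not increase the total number of edges in the pool, and every step decreases it. So there are polynomially many steps. Note also that $p\le2\delta z_P<1$.

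**Lemma 3.2** (Main Lemma). *For every outcome of the random choices, all linear programs in Figure 2 are feasible. The expected optimal value of the last one is at most $(3/2+\varepsilon)\,\mathsf{opt}$.*

**Lemma 3.3** (Rounding). *Let $q:V\to\mathbb Z_{\ge1}$ and let $y$ be feasible for $\mathsf{Path}(K,q)$. In polynomial time one can find a tree containing $K$, of cost at most $c(y)$, with degree at most $q(v)+1$ at each $v\in K$ and at most $q(v)+2$ elsewhere.*

*Proof. (of Main Theorem)* By the two lemmas, the algorithm returns a tree containing $R$, of expected cost at most $(3/2+\varepsilon)\,\mathsf{opt}$, with degrees at most $b(v)+\Gamma+2$. □

Lemma 3.3 rests on the following result of Singh and Lau [19], in the form given by Bansal, Khandekar and Nagarajan [1]. We recall the proof because we need parallel edges.

**Fact 3.4.** *Intersect the spanning tree polytope of a multigraph with integer degree bounds $q(v)$, $v\in W$, where $W\ne\emptyset$. If $y>0$ is a vertex of the resulting polytope, then some $v\in W$ meets at most $q(v)+1$ edges.*

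*Proof.* Suppose not. Uncrossing gives a laminar family $\mathcal L$ whose constraints form a basis of the tight spanning tree constraints. Extend it to a full basis by the tight degree constraints of a set $W'\subseteq W$. There are then $|\mathcal L|+|W'|$ edges. If $W'=\emptyset$, then $y$ is integral and the statement is clear.

Let each edge $e$ give $y_e$ tokens to the smallest set of $\mathcal L$ containing both its ends, and $(1-y_e)/2$ tokens to each end. Each set receives a positive integer, and each vertex of $W'$ receives at least $1$. Nothing is left for other vertices, so their edges have $y_e=1$ and lie in the span of $\mathcal L$. The degree constraints of all vertices sum to twice the all-ones vector, which is also in that span. Hence so is the sum of the constraints of $W'$, a contradiction. □

*Proof. (of Lemma 3.3)* We maintain a set $K'\supseteq K$, initially $K$, and a system $y$ of paths that is connected on $K'$. Let $y[v]=\sum_{P\ni v}y_P$. Put $q'=q$ on $K$ and $q'=q+1$ elsewhere.

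If $v\in K'$ or $y[v]\ge1$, we can *absorb* $v$ as follows. Remove the paths having $v$ in their interior, let $m$ be their total weight, and add $v$ to $K'$. The remaining system has deficiency at most $m$ if $v$ was already in $K'$, and at most $m+1$ otherwise. Splitting each removed path at $v$ and adding both halves restores connectivity. Indeed, the halves cross every partition at least as often as the path did, and if $v$ is new and forms a part by itself, they contribute $2m\ge m+1$.

By Lemma 2.2 we need only keep halves of total weight at most $m$ or $m+1$, respectively. An LP finds them. So $y[v]$ rises by at most $1$, and only if $v$ is new. The cost does not rise. For $v'\ne v$, neither $y[v']$ nor the number of paths containing $v'$ rises. From now on $v$ is interior to no path.

First absorb all vertices of $K$. Then absorb other vertices with $y[v]\ge1$ as long as there are any. Now $y[v]\le q'(v)$ on $K'$ and $y[v]<1$ elsewhere. Let $W=K'$, and repeat the following.

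View the current paths as edges of a multigraph on $K'$. Compute a cheapest vertex $y$ of its spanning tree polytope intersected with the constraints $y[v]\le q'(v)$ for $v\in W$ and $y[v]\le1$ for $v\notin K'$. By Fact 2.1(a) this LP is feasible and the cost does not rise. Delete the paths of weight $0$.

- If $y[v]=1$ for some $v\notin K'$, absorb $v$ and add it to $W$. Then $y[v]\le2\le q'(v)$.
- Otherwise, if $W\ne\emptyset$, Fact 3.4 applies. Remove from $W$ a vertex that lies on at most $q'(v)+1$ paths.
- Otherwise $y$ is a spanning tree of $K'$, and we stop. No path visits a vertex outside $K'$, since $y[v]<1$ there. So every path is a single edge of $G$.

Each vertex enters $K'$ at most once and leaves $W$ at most once. The total length of the paths never grows, so the running time is polynomial. The final degree of $v$ is at most $q'(v)+1$. □

**Theorem 3.5.** *Deg-ST has a deterministic polynomial time $(2,1,2)$-approximation algorithm.*

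*Proof.* Walk around an optimal tree, using every edge twice. Each vertex $v$ occurs at most $b(v)$ times in this closed walk. Cut the walk at one occurrence of each terminal, and shorten the segments to simple paths. These paths connect $R$ and cost at most $2\,\mathsf{opt}$. A terminal lies on at most $b(v)+1$ of them, and any other vertex on at most $b(v)$. Solve $\mathsf{Path}(R,q)$ with these bounds and apply Lemma 3.3. □

# 4 Proof of Main Lemma

Alongside the algorithm we maintain a distribution of ways to complete $F$ by links. It starts from an optimal tree, and its links are gradually replaced by purchases and by links taken from the LP solutions. The distribution is used only in the analysis.

**Witness links.** Take an optimal tree $T^*$ whose leaves are terminals, and root it at a terminal. Form a rooted tree $A$ from it in three steps.

1. Give each terminal that has children one more child, a leaf, by an edge of cost zero. The leaves now correspond to the terminals.
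2. Suppress the nodes with one child, adding up edge costs.
3. Call a node with at least $\Delta$ children a *hub*. Expand every other inner node into *binary* nodes, which have two children, using edges of cost zero.

The edges of $A$ correspond to edge-disjoint, possibly trivial, paths of $T^*$.

Let each inner node mark one of its child edges, uniformly and independently. Let $\ell(u)$ be the leaf reached from $u$ along marked edges. For each inner node $u$ and each unmarked child edge $uu'$, *create at $u$* the link that follows the path from $\ell(u)$ to $\ell(u')$. If $u$ is a hub, this link is a spider centered at the vertex of $u$. Otherwise it is a tree piece. By induction on $A$, these *old* links form a spanning tree on $R$. All old links through the edge above a node $u$ have the pin $\ell(u)$.

We partition the old links into *blocks*. The $d-1$ links of a hub with $d$ children are split into $\lceil(d-1)/\Delta\rceil$ blocks of size at most $\Delta$. For the other links, choose $\theta\in\{0,\dots,\Delta-1\}$ uniformly. In the forest induced by the binary nodes, delete each edge whose lower end has depth $\theta$ modulo $\Delta$ in $A$. The links created in one remaining component form a block, of size at most $k-1$.

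**Notation.** A *scenario* $\omega$ consists of an outcome of these random choices and a set $T_\omega$ of links forming a spanning tree of $K/F$. Each link of $T_\omega$ is either an old link of that outcome or is labelled *new*. For an edge $e$ of $A$ and a block $Q$, let $n_\omega(e,Q)$ be the number of links of $T_\omega\cap Q$ through $e$. The *potential* of the scenario is
$$\Phi_\omega\stackrel{\text{def}}{=}\sum_{e}\sum_Qc(e)\,H(n_\omega(e,Q))+c(\text{new links of }T_\omega).$$

The *price* of an old link $f\in T_\omega\cap Q$ is $\phi_\omega(f)=\sum_{e\in f}c(e)/n_\omega(e,Q)$. The price of a new link is its cost. Then $\phi_\omega(T_\omega)\le\Phi_\omega$. Suppose $\omega'$ arises from $\omega$ by replacing $T_\omega$ with a tree $T'$ made of links of $T_\omega$ and new links. Since $H(j-i)\le H(j)-i/j$,
$$\Phi_{\omega'}\le\Phi_\omega-\phi_\omega(T_\omega)+\phi_\omega(T').\tag{3}$$

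We write $\langle\cdot\rangle$ for the average over a finitely supported distribution of scenarios, and $\mathbb E$ for expectation over the coins of the algorithm. Such a distribution is a *$t$-certificate* if, for all $v$,
$$\langle\mathsf{cen}_v(T_\omega)\rangle\le B_t(v)\qquad\text{and}\qquad\langle\mathsf{load}_v(T_\omega)\rangle\le L_t.$$

We need four claims, whose proofs follow that of the lemma.

**Claim 4.1.** *Taking $T_\omega$ to be the set of all old links gives a $0$-certificate, with $\langle c(T_\omega)\rangle\le2\,\mathsf{opt}$ and $\langle\Phi_\omega\rangle\le\big(\frac32+\frac{2H(\Delta)+6}{\Delta}\big)\mathsf{opt}$.*

**Claim 4.2.** *If a $t$-certificate exists, then $\mathsf{Piece}(F,B_t,L_t)$ is feasible and has value at most $\langle\phi_\omega(T_\omega)\rangle$.*

**Claim 4.3** (Exchange). *Let $X$ be a connected system of edges. Let $Y+aP$ be connected, where $a>0$ and $P$ has at most $k$ pins. Then there is $0\le r\le X$, of total weight at most $k$, such that both $X-r+P$ and $Y+ar$ are connected.*

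**Claim 4.4** (Drift). *Let $U_0=0,U_1,U_2,\dots$ be a finite random sequence on a finite probability space. Let $a_i\ge0$ and $g_1\ge g_2\ge\dots\ge0$ be such that $a_i$ and $g_i$ are determined before step $i$. Suppose that, given the past, $U_i-U_{i-1}$ has mean at most $-\delta^2a_i$ and second moment at most $3k\delta a_i$. Then*
$$\mathbb E\sum_ig_ia_i\mathbf 1[U_{i-1}>D]\le\frac{3k}{2\delta D}\,\mathbb E\sum_ig_ia_i.$$

*Proof. (of Main Lemma)* Condition on the history before round $t$, and suppose that we have a $t$-certificate. By Claim 4.2 the LP of this round is feasible, and its value $\mathsf{lp}$ satisfies
$$\mathsf{lp}\le\langle\phi_\omega(T_\omega)\rangle\le\langle\Phi_\omega\rangle.\tag{4}$$
We construct a $(t+1)$-certificate for every outcome of the round.

**Exchange scheme.** For each scenario we keep two systems of links, initially $X_\omega=T_\omega$ and $Y_\omega=0$. They satisfy the invariant
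$$X_\omega\quad\text{and}\quad Y_\omega+\text{pool}\quad\text{are }F\text{-connected}.\tag{5}$$
Every vertex that enters $K$ is joined by $F$ to an earlier vertex of $K$. So the ground set $K/F$ changes only by identifications, and these preserve connectivity. We also keep a number $Z_v$ for each vertex, initially $0$. We call $v$ *overdrawn* when $Z_v>D$.

Cutting a piece preserves (5), because the fragments connect its pins. It also preserves the total cost and both total charges of the pool.

Suppose a spider with $j$ legs, weight $z_P$ and center $s\in K$ is discarded. Without it, $Y_\omega+\text{pool}$ has deficiency at most $z_P(j-1)$ on $K/F$. Pair each leg with a leg of length zero to get a new link centered at $s$. Adding these $j$ links with weight $z_P$ each restores connectivity. By Lemma 2.2 a subsystem of total weight at most $z_P(j-1)$ suffices, and we add it to $Y_\omega$. Its cost and charges are at most those of $z_PP$.

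Now consider a step with piece $P$. If some pin of $P$ is crowded, we add $z_P\Lambda(P)$ to every $Y_\omega$ and set $r_\omega=0$. This preserves (5).

Otherwise, before $\xi$ is drawn, apply Claim 4.3 on $K/F$ to $X_\omega$ and to $Y_\omega+\text{pool}$, with $z_PP$ still in the pool. Call the result $r_\omega$. Write $r_\omega=r'_\omega+r''_\omega$, where $r''_\omega$ consists of the links centered at overdrawn vertices. Let $\beta_\omega$ be the minimum of $1$ and the total weight of $r''_\omega$.

- If $\xi=1$, subtract $r_\omega$ from $X_\omega$. As $P$ is bought, (5) is preserved.
- If $\xi=0$, add $z_P\big(r'_\omega+\beta_\omega\Lambda(P)\big)$ to $Y_\omega$.

To check (5) in the second case, take a partition $\pi$ of $K/F$. If $\pi(P)=0$ or $\beta_\omega=1$, the added system contributes at least $z_P\pi(P)$. Otherwise $\pi(\Lambda(P))\ge1$ and $\beta_\omega\ge\pi(r''_\omega)$, so it contributes at least $z_P\pi(r_\omega)$. This suffices by Claim 4.3.

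Links taken from some $\Lambda(P)$ are labelled new and called *repairs*. Links of $r'_\omega$ keep their identity as links of $T_\omega$. At the end of each step, put $\rho_v=\langle\mathsf{cen}_v(r_\omega)\rangle$ and update
$$Z_v:=Z_v+\rho_v\zeta,\qquad\text{where }\zeta=\delta z_P-(1-\delta)\xi.$$
Note that $\sum_v\rho_v\le k$. Since $(1-\delta)(1+3\delta)\ge1+\delta$, we have, given the past,
$$\mathbb E\,\zeta\le-\delta^2z_P,\qquad\mathbb E\,\zeta^2\le\delta^2z_P^2+p\le3\delta z_P.\tag{6}$$

Let $x_\omega=(1-\delta)X_\omega+\delta Y_\omega$. When the round ends the pool is empty, so $x_\omega$ is $F$-connected. By Fact 2.1(a) it dominates a convex combination of spanning trees of $K/F$. We replace $T_\omega$ by a tree drawn from this combination. This defines the new distribution of scenarios.

**The charges.** Each new tree contains a link of $T_\omega$ at most once. By Fact 2.3, the links created during the round contribute at most $kL_t$ to $\mathsf{load}_v(Y_\omega)$. So the new average load is at most $L_t+\delta kL_t=L_{t+1}$.

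For the central charge, follow the quantity
$$J_v=\langle\mathsf{cen}_v(x_\omega)\rangle+\delta\,\mathsf{cen}_v(\text{pool}).$$
Initially $J_v\le B_t(v)$. Cleaning does not raise it. Neither does replacing $z_PP$ in the pool by at most $z_P\Lambda(P)$ in $Y_\omega$. Hence a step changes $J_v$ by at most $\rho_v\zeta$, and $J_v\le B_t(v)+Z_v$ throughout.

If $v$ is overdrawn at the start of a step, then $r'_\omega$ has no link centered at $v$, and $J_v$ does not rise. If it is not, then $Z_v\le D+k$ after the step. Therefore $J_v\le B_t(v)+D+k=B_{t+1}(v)$ at all times. The new distribution is thus a $(t+1)$-certificate.

**The cost of repairs.** Let $g_i$ and $z_i$ be the cost and weight of the piece in step $i$. Pad the round to a fixed length by steps with $g_i=z_i=0$. Cutting only makes pieces cheaper, so $g_1\ge g_2\ge\cdots$. Let $C$ be the total weighted cost of the discarded spiders. Then
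$$C+\sum_ig_iz_i=\mathsf{lp}.\tag{7}$$

Let $C_{\rm rep}$ be the cost of the repairs in $Y_\omega$, averaged over scenarios. In each step, $\langle\beta_\omega\rangle$ is at most the sum of $\rho_v$ over the overdrawn vertices. By Fact 2.3, step $i$ therefore adds to $C_{\rm rep}$ at most
$$2g_iz_i\Big(\#\{\text{crowded pins}\}+\sum_{v\text{ overdrawn}}\rho_v\Big).$$

Claim 4.4 applies to each sequence $Z_v$ with $a_i=z_i\rho_v$, by (6) and $\rho_v\le k$. It also applies to each sequence $N_v$, with $a_i=z_i$ if $v$ is a pin in step $i$ and $a_i=0$ otherwise, because $\xi-2p$ has mean $-p$ and second moment $p$. Over all these $2n$ sequences, the values $a_i$ sum to at most $2kz_i$. Hence
$$\mathbb E\,C_{\rm rep}\le2\cdot\frac{3k}{2\delta D}\cdot2k\cdot\mathsf{lp}=\delta\,\mathsf{lp}.\tag{8}$$

**The potential.** For $f\in T_\omega$, the value $x_\omega(f)$ starts at $1-\delta$ and changes by at most $r_\omega(f)\zeta$ in a step. By (6), at the end of the round
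$$\mathbb E\,x_\omega(f)\le1-\delta.\tag{9}$$
The other links of $x_\omega$ have average total cost at most $\delta(C+C_{\rm rep})$. By (3) and (9), the average potential rises in expectation by at most
$$-\delta\langle\phi_\omega(T_\omega)\rangle+\delta\,\mathbb E\,(C+C_{\rm rep}).$$
The expected cost of the purchases is at most $(1+3\delta)\delta\,\mathbb E\sum_ig_iz_i$. Add the two bounds and use (4), (7) and (8). It follows that $\langle\Phi_\omega\rangle+c(F)$ rises in expectation by at most
$$-\delta\,\mathsf{lp}+\delta\,\mathsf{lp}+3\delta^2\,\mathsf{lp}+\delta^2\,\mathsf{lp}\le4\delta^2\langle\Phi_\omega\rangle.$$
By (9), the average cost of the old links in $T_\omega$ also shrinks in expectation by a factor of at least $1-\delta$.

**The last LP.** Starting from Claim 4.1, we obtain an $M$-certificate for every outcome. Replace each link of $T_\omega$ by a simple path between its pins that is contained in it. Average over the scenarios, and add every edge of $F$ with weight $1$. By Fact 2.1(b) the resulting system $y$ is connected on $K$.

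Its cost is at most $c(F)+\langle\Phi_\omega\rangle+\langle c(\text{old links of }T_\omega)\rangle$. Since $(1-\delta)^M\le\delta$, the expectation of this sum is at most $\mathsf{opt}$ times the left side of (2).

It remains to bound $\sum_{P\ni v}y_P$. A link makes a total charge of at least $1$ at each of its vertices. So the sum is at most $B_M(v)+L_M+\deg_F(v)$.

A bought piece meets the current set $K$ only in its pins. Hence $v$ is a non-pin vertex of at most one bought piece, which adds at most $2k$ to its degree. Each bought piece with pin $v$ adds at most $k$.

In round $t$, every piece treated in a step has load at least $1$ at each of its pins. So the probabilities $p$ of the steps with pin $v$ sum to at most $2\delta L_t$. Just before the last purchase with pin $v$ in this round we have $N_v\le D$. There are therefore at most $D+1+4\delta L_t$ such purchases. Thus
$$\deg_F(v)\le2k+kM(D+1+2L_M),$$
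and $y$ is feasible for $\mathsf{Path}(K,b+\Gamma)$. □

It remains to prove the four claims.

*Proof. (of Claim 4.1)* Let $\nu(e)$ be the average number of old links through an edge $e$ of $A$. Suppose the upper end of $e$ has $d$ children and parent edge $e'$, with $\nu(e')=0$ at the root. If $e$ is unmarked, it lies in one link. If it is marked, it lies in the $d-1$ links created at its upper end and in all links through $e'$. So
$$\nu(e)=2(1-1/d)+\nu(e')/d,$$
and $\nu(e)\le2$ by induction. This gives $\langle c(T_\omega)\rangle\le2\,\mathsf{opt}$.

A vertex that is not a hub has degree at most $\Delta$ in $T^*$. Its average load is thus at most $2\Delta$, and it has no central charge. A hub with $d$ children has central charge $d-1\le b(v)$. It is loaded only by the links through its parent edge, so its average load is at most $4$. Hence we have a $0$-certificate.

For the potential, we bound the average of $\sum_QH(n_\omega(e,Q))$ for each edge $e$. If the upper end of $e$ is a hub with $d\ge\Delta$ children, the same two cases bound this average by
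$$1+\frac1d\Big(\Big\lceil\frac{d-1}\Delta\Big\rceil H(\Delta)+2\Big)\le1+\frac{2H(\Delta)+2}\Delta.\tag{10}$$

In general, let $u_1,u_2,\dots$ be the nodes above $e$, in order. Let $u_1,\dots,u_j$ be binary, where $j\ge0$ and $u_{j+1}$ is a hub or does not exist. Let $w$ be the number of links through $e$ created at $u_1,\dots,u_j$. These are the links created at $u_1,\dots,u_w$, and $\Pr[w\ge i]=2^{1-i}$ for $1\le i\le j$.

Given $w$, these links lie in a single block except with probability at most $(w-1)/\Delta$. In any case they contribute at most $w$. Since $\langle w(w-1)\rangle\le4$, their average contribution is at most $\sum_{i\le j}2^{1-i}/i+4/\Delta$.

Links created higher up pass through $e$ only if all of $u_1,\dots,u_j$ mark the edge toward $e$, which has probability $2^{-j}$. They are then the links through a fixed child edge of the hub $u_{j+1}$, so (10) applies to them. The total is at most
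$$s_j+\frac{2H(\Delta)+6}\Delta,\qquad\text{where } s_j=\sum_{i=1}^j\frac{2^{1-i}}i+2^{-j}.$$
Finally, $s_0=1$ and $s_{j+1}-s_j=2^{-j}\big(\frac1{j+1}-\frac12\big)$. So the largest value is $s_1=s_2=3/2$. □

*Proof. (of Claim 4.2)* Fix a scenario. The links of $T_\omega$ in one hub block share the marked leg. If there are $i\ge1$ of them, merge them into a spider with $i+1\le k$ legs. Its central charge is $i$, as before.

For every other block $Q$, view $T_\omega\cap Q$ as a forest on $R$. Merge the links of each nontrivial component into their union. This is a subtree of $T^*$ with at most $k$ pins, and its leaves are among them. Two old links through the same edge of $A$ share a pin, so these unions are edge-disjoint within the block.

Keep the new links as they are. The resulting pieces form a connected hypergraph on $K/F$, and neither charge has increased. An edge $e$ of $A$ is paid for once in each block with $n_\omega(e,Q)>0$, so the total cost is $\phi_\omega(T_\omega)$. Averaging over the scenarios gives the required solution. □

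*Proof. (of Claim 4.3)* By Fact 2.1(a) and convexity we may assume that $X$ is a spanning tree $T$. Let $\mathcal D$ be the convex hull of the incidence vectors of the sets $S\subseteq T$ for which $T-S+P$ is connected. Each such set has fewer than $k$ edges. Let
$$\mathcal C=\{r\in\mathbb R^T_{\ge0}: Y+ar\text{ is connected}\}.$$
We must show that $\mathcal C$ meets $\mathcal D$. The set $\mathcal C$ is closed, convex and closed upward, and $\mathcal D$ is a polytope. If they were disjoint, some $\lambda\in\mathbb R^T_{\ge0}$ would satisfy $\max_{r\in\mathcal D}\lambda\cdot r<\inf_{r\in\mathcal C}\lambda\cdot r$.

For $\tau\ge0$, let $\pi_\tau$ be the partition into the components of $\{f\in T:\lambda_f\le\tau\}$. Run Kruskal's algorithm on $T$ with weights $\lambda$, after identifying the pins of $P$. It rejects exactly $\pi_\tau(P)$ edges with $\lambda_f>\tau$. Hence
$$\max_{r\in\mathcal D}\lambda\cdot r\ge\int_0^\infty\pi_\tau(P)\,d\tau.$$

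Next run the process of Lemma 2.2 on $Y$, with $y$ a multiple of $T$ so large that no edge is saturated. Always choose an edge crossing $\pi^*$ with least $\lambda_f$. Consider the first time an edge with $\lambda_f>\tau$ is chosen. Then $\pi^*$ coarsens $\pi_\tau$. As $Y+aP$ is connected, the current deficiency is at most
$$|\pi^*|-1-\pi^*(Y)\le a\,\pi^*(P)\le a\,\pi_\tau(P).$$
This bounds all the weight added from then on. So the output $y'$ puts weight at most $a\,\pi_\tau(P)$ on the edges with $\lambda_f>\tau$. The vector $r=y'/a$ lies in $\mathcal C$ and has $\lambda\cdot r\le\int_0^\infty\pi_\tau(P)\,d\tau$, a contradiction. □

*Proof. (of Claim 4.4)* Let $\psi_i=\max(U_i,0)^2$ and $d_i=U_i-U_{i-1}$. Then $\psi_i\le\psi_{i-1}+2\max(U_{i-1},0)\,d_i+d_i^2$. Given the past, the mean of $\psi_i-\psi_{i-1}$ is therefore at most
$$a_i\big(3k\delta-2D\delta^2\,\mathbf 1[U_{i-1}>D]\big).$$
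On the other hand, setting $g_i=0$ after the last step and summing by parts,
$$\sum_ig_i(\psi_i-\psi_{i-1})=\sum_i(g_i-g_{i+1})\psi_i\ge0.$$
Taking expectations proves the claim. □

**Possible improvements?** We do not know whether ratio $\ln4+\varepsilon$ is possible with an additive constant violation. Our analysis cannot give it, because the first program of Figure 1 is not a relaxation and can cost nearly $\frac32\mathsf{opt}$.

To see this, join a terminal $s$ with $b(s)=d$ to $d$ non-terminals by edges of cost zero. Join each of these to its own pair of terminals by edges of cost one, so that $\mathsf{opt}=2d$. Up to $O_\varepsilon(1)$, connecting the pairs to $s$ uses all the central capacity of $s$ and costs $d$. Connecting the two terminals within each pair then costs another $2d$.

It also remains open whether ratio $3/2+\varepsilon$ is possible with a violation independent of $\varepsilon$, and whether any constant ratio is possible with degrees $b(v)+1$.

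**Extensions.** If a constant multiplicative violation is allowed, hubs are unnecessary and we match the ratio of [3].

**Theorem 4.5.** *For every fixed $\varepsilon>0$, Deg-ST has a randomized polynomial time $(\ln4+\varepsilon,\,O_\varepsilon(1),\,0)$-approximation algorithm.*

*Proof.* Use the vertex-dependent load bounds $L_t(v)=2b(v)(1+\delta k)^t$. Define $\Gamma(v)$ by the formula for $\Gamma$ with $L_M(v)$ in place of $L_M$, so that $\Gamma(v)=O_\varepsilon(b(v))$. When constructing $A$, expand every inner node into binary nodes.

Since $\nu(e)\le2$, the initial average load at $v$ is at most $2b(v)$. There are no hubs, so the proof of Claim 4.1 bounds the average contribution of each edge by
$$\sum_{i\ge1}\frac{2^{1-i}}i+\frac4\Delta=\ln4+\frac4\Delta.$$
The rest of the argument uses the load bounds one vertex at a time and is unchanged. It suffices to choose $\Delta$ and $\delta$ with $(1+4\delta^2)^M(\ln4+4/\Delta)+2\delta\le\ln4+\varepsilon$. □

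# References

[1] N. Bansal, R. Khandekar and V. Nagarajan. Additive guarantees for degree-bounded directed network design. *SIAM J. Comput.*, 2009.

[2] A. Borchers and D.-Z. Du. The $k$-Steiner ratio in graphs. *SIAM J. Comput.*, 1997.

[3] J. Byrka, F. Grandoni, T. Rothvoß and L. Sanità. Steiner tree approximation via iterative randomized rounding. *J. ACM*, 2013.

[4] D. Chakrabarty, J. Könemann and D. Pritchard. Hypergraphic LP relaxations for Steiner trees. arXiv:0910.0281.

[5] C. Chekuri, J. Vondrák and R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. *FOCS*, 2010.

[6] Z. Friggstad and R. Mousavi. Bi-criteria approximation algorithms for bounded-degree subset TSP. *ISAAC*, 2022.

[7] M. Fürer and B. Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. *J. Algorithms*, 1994.

[8] M. X. Goemans. Minimum bounded degree spanning trees. *FOCS*, 2006.

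[9] M. X. Goemans, N. Olver, T. Rothvoß and R. Zenklusen. Matroids and integrality gaps for hypergraphic Steiner tree relaxations. *STOC*, 2012.

[10] K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica*, 2001.

[11] L. C. Lau, J. Naor, M. R. Salavatipour and M. Singh. Survivable network design with degree or order constraints. *SIAM J. Comput.*, 2009.

[12] L. C. Lau and M. Singh. Additive approximation for bounded degree survivable network design. *STOC*, 2008; *SIAM J. Comput.*, 2013.

[13] L. C. Lau and H. Zhou. A unified algorithm for degree bounded survivable network design. *Math. Program.*, 2015.

[14] J. Lee, J. Kwak and H.-C. An. Improved algorithms for bounded-degree (subset) traveling salesman problems. arXiv:2606.31907, 2026.

[15] A. Louis and N. K. Vishnoi. Improved algorithm for degree bounded survivable network design problem. *SWAT*, 2010; arXiv:0911.4544.

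[16] P. Paschmanns and V. Traub. The bidirected cut relaxation for Steiner tree: better integrality gap bounds and the limits of moat growing. arXiv:2602.19879, 2026.

[17] R. Ravi, M. V. Marathe, S. S. Ravi, D. J. Rosenkrantz and H. B. Hunt III. Approximation algorithms for degree-constrained minimum-cost network-design problems. *Algorithmica*, 2001.

[18] A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.

[19] M. Singh and L. C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. *J. ACM*, 2015.

[20] V. Traub and R. Zenklusen. Local search for weighted tree augmentation and Steiner tree. *SODA*, 2022.

[21] A. Zelikovsky. An 11/6-approximation algorithm for the network Steiner problem. *Algorithmica*, 1993.
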